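\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{theorem}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\DeclareMathOperator{\FF}{FF}
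\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Trace}{Trace}

\title{Numerically flat bundles on relative Fargues--Fontaine curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a connected smooth proper rigid analytic space over a complete extension of $\Qp$. We show that the continuous $\Qp$-representations of the profinite \'etale fundamental group of $X$ correspond exactly to the nef vector bundles of degree $0$ on the relative Fargues--Fontaine curve over $X$. This is a $p$-adic counterpart of theorems of Narasimhan--Seshadri and Demailly--Peternell--Schneider, with compact monodromy in place of unitary monodromy. A version holds for every smooth space without boundary over an algebraically closed field. In particular, pointwise ample bundles on relative curves need not be globally ample, which answers a question of Kedlaya and Liu. We also compute an ample cone explicitly; its boundary usually has irrational slope. The main tool is a Harnack inequality for Frobenius eigenvectors.
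\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

In complex geometry, the vector bundles which come from unitary representations of the fundamental group can be recognized algebraically. On a compact Riemann surface, the irreducible unitary representations give the stable bundles of degree $0$, by the theorem of Narasimhan and Seshadri \cite{NS}. In any dimension one can use positivity instead of stability. A vector bundle on a compact K\"ahler manifold is \emph{numerically flat} if it is nef and its first Chern class vanishes. Demailly, Peternell, and Schneider proved that these bundles are exactly the successive extensions of unitary flat bundles \cite[Theorem~1.18]{DPS}.

In $p$-adic Hodge theory, the relevant vector bundles live on the curve of Fargues and Fontaine \cite{FF}. Kedlaya and Liu \cite{KL} attached to each rigid analytic space $X$ a category of vector bundles on a relative curve $\FF_X$. They showed that the $\Qp$-local systems $\LL$ on $X$ correspond to the bundles $\calE(\LL)$ which are semistable of degree $0$ over each point of $X$. This resembles the theorem of Narasimhan and Seshadri, except that nothing in it plays the part of the unitary group: the monodromy of $\LL$ need not be compact. The purpose of this paper is to show that compactness is detected by positivity, as it is over the complex numbers.

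\subsection{Local systems and lattices}

A $\Qp$-local system always contains $\Zp$-lattices locally, but it may have no global lattice. De Jong \cite{dJ} identified $\Qp$-local systems with the representations of a certain noncompact fundamental group. The ones with a lattice are the representations of the usual profinite group $\pi_1^{\text{\'et}}(X)$. The two classes already differ on the projective line, where the period map for the Lubin--Tate space gives a local system with monodromy $\SL_2(\Qp)$.

The difference matters only for global questions. For example, Du's local $p$-adic monodromy theorem \cite{Du} applies to all de Rham $\Qp$-local systems, while the global theorem for curves of Diao, Moon, and Yao \cite{DMY} is stated for $\Zp$-local systems. No condition on the individual fibres of $\calE(\LL)$ can tell the two classes apart.

\subsection{Numerical flatness}

For $S$ an affinoid perfectoid space, vector bundles on $\FF_S$ are the same as vector bundles on a scheme with an ample line bundle $\calO(1)$. There is thus a scheme-theoretic notion of ampleness, called \emph{global ampleness} in \cite[\S 8.8]{KL}. We say that a bundle $\calE$ on $\FF_X$ is \emph{nef} if $\calE^{\otimes n}(1)$ is globally ample on $\FF_S$ for every $n \geq 1$ and every affinoid perfectoid $S$ over $X$. We say that $\calE$ is \emph{numerically flat} if it is nef of degree $0$.

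Our main result is that for $X$ connected, smooth, and proper, the functor $\LL \mapsto \calE(\LL)$ gives an equivalence
\[
\left\{ \begin{array}{c} \text{continuous finite-dimensional} \\ \Qp\text{-representations of } \pi_1^{\text{\'et}}(X) \end{array} \right\}
\cong
\left\{ \begin{array}{c} \text{numerically flat} \\ \text{vector bundles on } \FF_X \end{array} \right\}
\]
(Theorem~\ref{T:proper}). The space $X$ need not be algebraic, and nothing is assumed about its reduction. There is also a cohomological form: $\LL$ has a lattice if and only if $H^1(\FF_S, \calE(\LL)^{\otimes n}(1)) = 0$ for all $n$ and $S$. More generally, let $X$ be any connected smooth space without boundary over an algebraically closed field. Then the numerically flat bundles are those coming from successive extensions of local systems with lattices (Theorem~\ref{T:main}).

\subsection{Pointwise and global ampleness}

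Kedlaya and Liu proved that a bundle on $\FF_S$ with positive slopes at every point becomes globally ample locally on $S$ \cite[Theorem~8.8.15]{KL}. They asked whether it is globally ample on $S$ itself, and singled out the positive twists of \'etale bundles as a test case \cite[Remark~8.8.16]{KL}. The answer is negative, even over the perfectoid torus (Example~\ref{E:LT}).

For one family of bases we find the exact condition (Theorem~\ref{T:cone}). Take a Tate curve in characteristic $p$ whose skeleton has length $L$, remove an open disc at distance $D>0$ from the skeleton, and let $S$ be the perfection of what remains. Let $\LL$ have rank $1$ and monodromy $p$ around the skeleton. Then for $m>0$,
\[
\calE(\LL)^{\otimes a}(m) \text{ is globally ample}
\quad \Longleftrightarrow \quad
p^{a/m} + p^{-a/m} < 2 + L/D.
\]
For large $D$ we obtain a line bundle of degree $1$ such that no positive power has a nonzero section and $H^1$ is infinite-dimensional (Corollary~\ref{C:no sections}). Thus some localization on the base is necessary in the vanishing theorem for bundles of positive slopes of Fargues and Scholze \cite[Proposition~II.3.4]{FS}.

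\subsection{Frobenius eigenvectors and potential theory}

A section of $\calO(m)$ is a period $f$ satisfying $\varphi(f) = p^m f$. We show that on a connected smooth curve without boundary, the norms of $f$ at two given points of type $2$ differ by a factor of at most $p^{km}$, where $k$ does not depend on $f$ or $m$ (Theorem~\ref{T:harnack}). The proof starts from the ordinary Harnack inequality, which compares the valuations of a bounded function at the two points up to a factor $p^k$. Multiplying valuations by $p^k$ amounts to applying $\varphi^k$, and on $f$ this is multiplication by $p^{km}$.

A section of $\calE(\LL)^{\otimes n}(m)$ gives a vector of such periods on a covering space. An element $g$ of the monodromy group acts on this vector through $g^{\otimes n}$. If there are enough sections, the eigenvalues of $g$ must therefore have valuation at most $km/n$ in absolute value (Proposition~\ref{P:curve}). For a nef bundle, $m/n$ can be made arbitrarily small. To pass from curves to general $X$, we approximate each element of the monodromy group by the monodromy along a smooth affinoid curve, obtained by smoothing a cycle of curves in $X$ (Proposition~\ref{P:smoothing}).

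\subsection{Contact with earlier work}

The easy direction of our theorem, that a local system with a lattice gives a nef bundle, is due to Kedlaya and Liu \cite[Corollary~8.8.7]{KL}. The local system on the Tate curve also appears in their work, as an example without a lattice \cite[Example~8.5.17]{KL}. The potential theory we use is standard \cite{BPR, Th}, and so is the method of smoothing nodes by an implicit function theorem.

The idea of playing monodromy against the growth of functions comes from the counterexamples of Skoda \cite{Sk} and Coeur\'e--Loeb \cite{CL} to Serre's problem on fibre bundles with Stein base and fibre. The closest analogue of Theorem~\ref{T:cone} that we know is due to Zaffran \cite{Za}. It decides whether certain bundles over an annulus are Stein by comparing the spectral radius of the monodromy with the modulus of the annulus.

\subsection{Further goals}

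These results are much narrower in scope than \cite{KL}, on which they depend, and they leave two natural problems open.
\begin{itemize}
\item
We do not classify the numerically flat bundles over spaces with boundary. Remark~\ref{R:boundary} indicates that the answer there is different.
\item
We give no criterion for global ampleness of arbitrary bundles, and in particular none when the slope polygon varies. By Theorem~\ref{T:cone}, any such criterion must involve the metric geometry of the base.
\end{itemize}

\section{Positivity on relative curves}

We begin by collecting what we need from \cite{KL} and \cite{dJ}. References to \cite{KL} follow the version dated May 2, 2015.

\setcounter{theorem}{0}
\begin{convention}
Fix a prime $p$, put $v = -\log_p|\cdot|$, and normalize $v(p)=1$ in characteristic $0$. Let $C$ denote a complete algebraically closed nonarchimedean extension of $\Qp$. Rigid spaces are assumed separated, and smoothness is meant in the rigid sense, so that an affinoid can be smooth. Points, neighborhoods, and boundaries are those of the associated Berkovich space. The spaces without boundary include proper spaces and analytifications of varieties. The \emph{interior} of an affinoid curve is the complement of its finite Shilov boundary.
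\end{convention}

\subsection{Frobenius eigenvectors}

\begin{defn} \label{D:norms}
Let $R$ be a perfect uniform Banach algebra over an analytic field of characteristic $p$. Write $\alpha$ for its spectral norm, $R^\circ$ for its unit ball, and $\calM(R)$ for its Berkovich spectrum. For a power-multiplicative seminorm $\beta \leq \alpha$ and $s>0$, define a seminorm on $W(R^\circ)[p^{-1}]$ by
\[
\lambda(\beta^s)\Big(\sum_i p^i [x_i]\Big) = \max_i \{p^{-i} \beta(x_i)^s\}.
\]
Let $\tilde{\calR}^+_R$ be the completion of $W(R^\circ)[p^{-1}]$ for the norms $\lambda(\alpha^s)$, $s>0$. Each $\lambda(\beta^s)$ extends to this ring by continuity, and
\begin{equation} \label{eq:frobenius}
\lambda(\beta^s) \circ \varphi = \lambda(\beta^{ps}).
\end{equation}
For $f \neq 0$, the function $s \mapsto \lambda(\alpha^s)(f)$ is continuous and nowhere zero \cite[Lemmas~5.2.1 and~5.2.5]{KL}. For $m \geq 0$, put
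\[
P_{R,m} = \{f \in \tilde{\calR}^+_R : \varphi(f) = p^m f\}.
\]
For a nonempty closed subset $B$ of $\calM(R)$, put $|x|_B = \max_{\beta \in B} \beta(x)$ and
\[
\|f\|_B = \lambda(|\cdot|_B)(f) = \max_{\beta \in B} \lambda(\beta)(f).
\]
The function $\beta \mapsto \lambda(\beta)(f)$ is continuous on $\calM(R)$, since it is a uniform limit of continuous functions. It is compatible with pullback along morphisms of perfectoid spaces.
\end{defn}

\begin{defn}
Let $S$ be an affinoid perfectoid space whose tilt has coordinate ring $R$. The relative curve $\FF_S$ and the scheme $\Proj(\bigoplus_m P_{R,m})$ have the same vector bundles, with the same cohomology \cite[Theorems~8.7.7 and~8.7.13]{KL}. We use the notation $\FF_S$ for both. We have $H^0(\FF_S, \calO(m)) = P_{R,m}$ for $m \geq 0$ \cite[Corollary~8.7.9]{KL}. These groups form a pro-\'etale sheaf, which we denote by $P_m$.
\end{defn}

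\subsection{Nef bundles}

\begin{defn}
Let $S$ be affinoid perfectoid. Following \cite[Definition~8.8.2]{KL}, a vector bundle $\calF$ on $\FF_S$ is \emph{globally ample} if for each $e \in \ZZ$, the bundle $\calF^{\otimes t}(e)$ is generated by global sections for all large $t$. We say that $\calE$ is \emph{nef} if $\calE^{\otimes n}(1)$ is globally ample for all $n \geq 1$.
\end{defn}

\begin{prop}[Kedlaya--Liu] \label{P:KL}
Let $\calF$ be a vector bundle on $\FF_S$, for $S$ affinoid perfectoid.
\begin{enumerate}
\item[(a)]
The bundle $\calO(1)$ is globally ample. If some positive tensor power of $\calF$ is globally ample, then so is $\calF$.
\item[(b)]
The bundle $\calF$ is globally ample if and only if for each $e \in \ZZ$, we have $H^1(\FF_S, \calF^{\otimes t}(e)) = 0$ for all large $t$.
\item[(c)]
If $\calF$ is globally ample, then its slopes at every point of $S$ are positive.
\item[(d)]
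If $\calF$ comes from a $\Zp$-local system on $S$, then $H^1(\FF_S, \calF(1)) = 0$.
\end{enumerate}
\end{prop}
\begin{proof}
For (a), see \cite[Lemmas~8.8.3 and~8.8.4]{KL}. For (b), see \cite[Proposition~8.8.6]{KL}. For (c), see \cite[Theorem~8.8.15]{KL}. For (d), see \cite[Theorem~8.5.6 and Corollary~8.8.7]{KL}.
\end{proof}

\begin{lemma} \label{L:H1 to nef}
If $H^1(\FF_S, \calE^{\otimes n}(1)) = 0$ for all $n \geq 1$, then $\calE$ is nef.
\end{lemma}
\begin{proof}
By \cite[Remark~8.7.6]{KL}, quasicoherent sheaves on the scheme $\FF_S$ have no cohomology above degree $1$, and $\calO(1)$ has a section with affine zero locus. Multiplication by this section therefore induces a surjection $H^1(\calF) \to H^1(\calF(1))$ for every bundle $\calF$. Hence $H^1(\calE^{\otimes nt}(t+e)) = 0$ whenever $t \geq 1$ and $t + e \geq 1$. Now apply Proposition~\ref{P:KL}(b).
\end{proof}

\begin{defn} \label{D:global}
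Let $X$ be a rigid space over a complete extension of $\Qp$. We use the category of vector bundles on $\FF_X$ from \cite[Definition~9.3.9]{KL}. Such a bundle can be pulled back to $\FF_S$ for any affinoid perfectoid $S$ over $X$ \cite[Remark~9.3.17]{KL}. By \cite[Theorem~9.3.13]{KL}, the functor $\LL \mapsto \calE(\LL) = \LL \otimes_{\Qp} \calO$ is an equivalence between $\Qp$-local systems on $X$ and pointwise semistable bundles of degree $0$ on $\FF_X$.

A bundle on $\FF_X$ is \emph{nef} if its pullback to every affinoid perfectoid over $X$ is nef. It is \emph{numerically flat} if it is nef and has degree $0$ at every point of $X$.
\end{defn}

\subsection{Monodromy and lattices}

From now on, \emph{local system} means $\Qp$-local system. A \emph{lattice} in $\LL$ is a $\Zp$-local system $T \subset \LL$ with $T[p^{-1}] = \LL$.

\begin{defn} \label{D:monodromy}
Let $X$ be a connected analytic space with a geometric point $x$. An \emph{\'etale covering space} of $X$ is a space over $X$ which, locally on $X$, is a disjoint union of finite \'etale covers. De Jong defines a topological group $\pi_1^{\mathrm{dJ}}(X,x)$ with the following properties \cite[Theorems~2.10 and~4.2]{dJ}.
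\begin{enumerate}
\item[(a)]
The connected components of an \'etale covering space correspond to the orbits of $\pi_1^{\mathrm{dJ}}(X,x)$ on its fibre over $x$. Every transitive discrete $\pi_1^{\mathrm{dJ}}(X,x)$-set occurs as such a fibre, and morphisms of covering spaces correspond to equivariant maps.
\item[(b)]
Local systems on $X$ correspond to continuous finite-dimensional $\Qp$-representations of $\pi_1^{\mathrm{dJ}}(X,x)$.
\end{enumerate}
The \emph{monodromy group} $M$ of a local system $\LL$ is the closure of the image of $\pi_1^{\mathrm{dJ}}(X,x)$ in $\GL(\LL_x)$. For $H$ a compact open subgroup of $M$, let $X_H \to X$ be the connected covering space with fibre $M/H$. We say that $\LL$ is \emph{distal} if all eigenvalues of all elements of $M$ have absolute value $1$.
\end{defn}

\begin{lemma} \label{L:distal}
A local system on a connected analytic space is distal if and only if it is a successive extension of local systems admitting lattices.
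\end{lemma}
\begin{proof}
It suffices to show that an irreducible distal local system has a lattice. Let $A$ be the $\Qp$-span of $M$ in $\mathrm{End}(\LL_x)$. This algebra has a faithful simple module, so it is simple and the trace pairing on it is nondegenerate. Choose a basis $g_1,\dots,g_s$ of $A$ consisting of elements of $M$. For every $g \in M$, the traces $\Trace(g g_i)$ lie in $\Zp$. Hence $M$ is bounded, and so it stabilizes a lattice.
\end{proof}

The next lemma is a variant of \cite[Remark~8.4.9]{KL}.

\begin{lemma} \label{L:extension}
On a quasicompact and quasiseparated rigid or perfectoid space, an extension of two local systems admitting lattices admits a lattice.
\end{lemma}
\begin{proof}
Let $0 \to \LL_1 \to \LL \to \LL_2 \to 0$ be exact, and let $T_j$ be a lattice in $\LL_j$. By \cite[Proposition~8.4.6]{KL}, there are finitely many quasicompact open subspaces $U_i$ covering the space, over each of which $\LL$ has a lattice $\Lambda_i$. After rescaling $\Lambda_i$ and intersecting it with the preimage of $T_2$, we may assume that its image in $\LL_2$ is $T_2$. For large $b$, we have $\LL_1 \cap (\Lambda_i + \Lambda_j) \subseteq p^{-b} T_1$ on each $U_i \cap U_j$. The lattices $\Lambda_i + p^{-b} T_1$ then agree on overlaps.
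\end{proof}

\section{A Harnack inequality}

We next compare the sizes of a Frobenius eigenvector at different points of a curve.

\subsection{Bounded functions on curves}

\begin{hypothesis}
Throughout this subsection, let $V$ be a connected smooth affinoid curve over a complete algebraically closed nonarchimedean field of residue characteristic $p$.
\end{hypothesis}

By semistable reduction, any finite set of points of type $2$ is contained in the vertex set of a \emph{skeleton} $\Gamma \subset V$ (see \cite{BPR, Th}). This is a finite metric graph whose vertices include the Shilov boundary, whose open edges are the skeleta of open annuli, and whose complement is a disjoint union of open discs. We may assume that it has no loop edges and no multiple edges.

\begin{lemma} \label{L:superharmonic}
Let $x$ be a vertex of $\Gamma$ in the interior of $V$. Let $x_1,\dots,x_s$ be the adjacent vertices, joined to $x$ by edges of lengths $\ell_1,\dots,\ell_s$. Then for all nonzero $g \in \calO(V)$,
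\[
\sum_{i=1}^s \frac{v(g(x_i))}{\ell_i} \leq v(g(x)) \sum_{i=1}^s \frac{1}{\ell_i}.
\]
\end{lemma}
\begin{proof}
Put $u = v(g)$. The outgoing slopes of $u$ at $x$ are the orders of vanishing of a nonzero rational function on the residue curve at $x$. That curve is complete because $x$ is interior, so the slopes add up to zero. A direction not along $\Gamma$ points into an open disc, so the slope in that direction is nonnegative. Hence the slopes along $\Gamma$ have sum at most $0$. Finally, $u$ is concave on each edge, so its slope from $x$ towards $x_i$ is at least $(u(x_i) - u(x))/\ell_i$.
\end{proof}

\begin{lemma} \label{L:three circles}
Let $y, y'$ be points of type $2$ in the same connected component of the interior of $V$. Then there is an integer $k \geq 0$ with the following properties.
\begin{enumerate}
\item[(a)]
For all $g \in \calO(V)^\circ$, we have $|g(y')| \leq |g(y)|^{p^{-k}}$.
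\item[(b)]
In characteristic $0$, let $R$ be the tilt of an affinoid perfectoid pro-finite \'etale cover of $V$. In characteristic $p$, let $R$ be the completed perfection of $\calO(V)$. Let $B, B' \subseteq \calM(R)$ be the fibres over $y,y'$. Then $|x|_{B'} \leq |x|_B^{p^{-k}}$ for all $x \in R^\circ$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a skeleton having $y$ and $y'$ among its vertices. An arc from $y'$ to $y$ in the interior of $V$ runs along the skeleton and meets only interior vertices. For nonzero $g \in \calO(V)^\circ$ we have $v(g) \geq 0$ everywhere. By Lemma~\ref{L:superharmonic}, passing from one vertex of the arc to the next multiplies $v(g)$ by at most a constant independent of $g$. Hence $v(g(y)) \leq p^k v(g(y'))$ for a suitable $k$, proving (a).

In characteristic $p$, part (b) follows by taking $p$-power roots and limits. In characteristic $0$, first consider a finite \'etale cover $V' \to V$ and $g \in \calO(V')^\circ$. The characteristic polynomial $T^d + e_1 T^{d-1} + \cdots + e_d$ of $g$ has coefficients in $\calO(V)^\circ$. The maximum of $|g|$ on the fibre over any $z \in V$ equals $\max_j |e_j(z)|^{1/j}$. Applying (a) to the $e_j$ gives the desired inequality for $g$, with the same $k$. It then holds by continuity on the unit ball of the completed direct limit. We conclude by applying it to $\theta([x])$, which has the same absolute value as $x$ at each point.
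\end{proof}

\subsection{Eigenvectors on curves}

\begin{lemma} \label{L:doubling}
Let $R$ be as in Definition~\ref{D:norms}, and let $B,B'$ be nonempty closed subsets of $\calM(R)$. Suppose that $|x|_{B'} \leq |x|_B^{p^{-k}}$ for all $x \in R^\circ$. Then
\[
\|f\|_{B'} \leq p^{km} \|f\|_B \qquad (m \geq 0, \ f \in P_{R,m}).
\]
\end{lemma}
\begin{proof}
Comparing Teichm\"uller coefficients and using \eqref{eq:frobenius}, we obtain
\[
\|f\|_{B'} \leq \lambda\big(|\cdot|_B^{p^{-k}}\big)(f) = \|\varphi^{-k}(f)\|_B
\]
for all $f \in W(R^\circ)[p^{-1}]$. By continuity, the same holds on $\tilde{\calR}^+_R$. For $f \in P_{R,m}$ we have $\varphi^{-k}(f) = p^{-km} f$, whose norm is $p^{km}\|f\|_B$.
\end{proof}

\begin{theorem} \label{T:harnack}
Let $Y$ be a connected smooth curve over $C$ without boundary, and let $y,y' \in Y$ be points of type $2$. Then there is an integer $k \geq 0$ with the following property. For every perfectoid pro-finite \'etale cover $Z \to Y$, with fibres $B,B'$ over $y,y'$, we have
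\[
\|f\|_{B'} \leq p^{km} \|f\|_B \qquad (m \geq 0, \ f \in P_m(Z)).
\]
\end{theorem}
\begin{proof}
Since $Y$ has no boundary, it is covered by open subsets each of which is a component of the interior of a connected affinoid domain $V$. Points of type $2$ are dense, and the assertion is transitive in $(y,y')$. We may thus assume that $y$ and $y'$ lie in one such subset. Choose an affinoid perfectoid pro-finite \'etale cover of $V$ which dominates $Z \times_Y V$ \cite[Lemma~9.2.5]{KL}. Pulling $f$ back to it changes neither side of the inequality. The claim now follows from Lemmas~\ref{L:three circles} and~\ref{L:doubling}.
\end{proof}

\section{Monodromy and positivity}

We now use the Harnack inequality to bound monodromy, first on curves and then in general.

\subsection{The case of curves}

\begin{prop} \label{P:curve}
Let $V$ be a connected smooth affinoid curve over $C$, and let $Y$ be a connected component of its interior. Let $S \to V$ be an affinoid perfectoid pro-finite \'etale cover. Let $\LL$ be a local system on $V$, and let $g$ belong to the monodromy group of $\LL|_Y$. Then there is an integer $k \geq 0$ such that whenever $n \geq 1$, $m \geq 0$, and $\calE(\LL)^{\otimes n}(m)$ is generated by global sections on $\FF_S$, every eigenvalue $c$ of $g$ satisfies
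\[
|v(c)| \leq km/n.
\]
In particular, if $\calE(\LL)$ is nef on $\FF_S$, then $\LL|_Y$ is distal.
\end{prop}
\begin{proof}
We may take the base point to lie over a point $y \in Y$ of type $2$. Let $E$ be the stalk of $\LL$ there, and let $M \subseteq \GL(E)$ be the monodromy group of $\LL|_Y$. The inverse limit of the connected curves $Y_H$, for $H$ compact open in $M$, is a pro-\'etale right $M$-torsor over $Y$. Its geometric points are certain isomorphisms from $E$ to stalks of $\LL$. Put
\[
Z = \Big(\varprojlim_H Y_H\Big) \times_V S.
\]
Then $M$ acts on $Z$, and $Z$ is a perfectoid pro-finite \'etale cover of each $Y_H$.

Fix $H$ and a point of $Y_H$ above $y$, and let $B$ be the fibre of $Z$ over this point. The translate $Bg$ is the fibre over a point of $Y_{g^{-1}Hg}$. Put $H' = H \cap g^{-1}Hg$. Both $B$ and $Bg$ are then preimages of nonempty finite sets of points of $Y_{H'}$. These points lie over $y$, so they have type $2$. Applying Theorem~\ref{T:harnack} to the connected curve $Y_{H'}$, we find $k$ such that
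\begin{equation} \label{eq:translate}
\|h\|_{Bg} \leq p^{km} \|h\|_B \qquad (m \geq 0, \ h \in P_m(Z)).
\end{equation}

Now suppose that $\calE(\LL)^{\otimes n}(m)$ is generated by global sections on $\FF_S$. By quasicompactness, finitely many sections $f_1,\dots,f_s$ suffice. Over $Z$ the local system is trivial, so we may pair $f_i$ with any $w \in (E^\vee)^{\otimes n}$ to get $f_{i,w} \in P_m(Z)$. The pullback of $f_{i,w}$ along the action of $g$ is $f_{i,gw}$. Define
\[
N(w) = \max_i \|f_{i,w}\|_B.
\]
This is a seminorm on the $\Qp$-vector space $(E^\vee)^{\otimes n}$, and we claim that it is a norm. Choose $z \in B$. A nonzero $w$ defines a surjection $\calE(\LL)^{\otimes n}(m) \to \calO(m)$ on the Fargues--Fontaine curve of $\calH(z)$. This surjection cannot kill all of the generators $f_i$. So some $f_{i,w}$ is nonzero at $z$, and $N(w)>0$.

By \eqref{eq:translate},
\[
N(gw) = \max_i \|f_{i,w}\|_{Bg} \leq p^{km} N(w).
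\]
The spectral radius of $g$ on $(E^\vee)^{\otimes n}$ is therefore at most $p^{km}$. Since $c^{-n}$ is an eigenvalue on this space, we get $v(c) \leq km/n$. The same argument for $g^{-1}$ gives the opposite bound, after increasing $k$.

If $\calE(\LL)$ is nef, then for every $n$ there is $t \geq 1$ for which $\calE(\LL)^{\otimes nt}(t)$ is generated by global sections. Thus $|v(c)| \leq k/n$ for all $n$, and $v(c)=0$.
\end{proof}

\begin{example} \label{E:LT}
The Lubin--Tate period map gives a local system $\LL$ of rank $2$ on $X = \PP^1_C$ with monodromy group $\SL_2(\Qp)$ \cite[\S 7]{dJ}; here we take $C = \mathbb{C}_p$. Use $0$ as base point. Choose $g$ and a compact open subgroup $H$ such that every element of $gH$ has an eigenvalue of nonzero valuation. In the curve $X_H$, join the points $H$ and $gH$ above $0$ by an arc. An arc contains no $C$-rational points other than its ends, so this one lies over the open disc $|z| < p^N$ for some $N$. Hence $\LL$ is not distal on that disc.

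Pull $\LL$ back to the circle $V = \{|T|=1\}$ along $z = p^{-N}(T-1)$. The residue disc of $T=1$ is a component of the interior of $V$, and it maps isomorphically to the disc $|z|<p^N$. By Proposition~\ref{P:curve}, $\calE(\LL)$ is not nef over the perfectoid algebra $C\langle T^{\pm 1/p^\infty}\rangle$. So for some $n$, the bundle $\calE(\LL)^{\otimes n}(1)$ is not globally ample, although all of its slopes equal $1$.
\end{example}

\subsection{Realizing monodromy on affinoid curves}

Theorem~\ref{T:harnack} gives no control across a node, so a chain of curves in $X$ is not enough to apply Proposition~\ref{P:curve}. We need a single smooth curve.

\begin{prop} \label{P:smoothing}
Let $X$ be a connected smooth rigid space over $C$ without boundary, and let $x \in X(C)$. Let $\LL$ be a local system on $X$ with monodromy group $M \subseteq \GL(\LL_x)$. Let $H$ be a compact open subgroup of $M$, and let $g \in M \setminus H$. Then there exist a connected smooth affinoid curve $V$, a morphism $V \to X$, and a component $Y$ of the interior of $V$, such that the monodromy group of $\LL|_Y$ contains an element of $gH$, under a suitable identification of stalks.
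\end{prop}
\begin{proof}
Put $d = \dim X$. Let $x', x'' \in X_H(C)$ be the points above $x$ given by the cosets $H$ and $gH$.

\emph{Step 1: a cycle of curves.}
Any two $C$-points of a connected smooth space without boundary can be joined by a finite chain of morphisms from connected smooth curves without boundary, with consecutive curves meeting at $C$-points \cite[Theorem~4.1.1]{Ber}. (This refines \cite[Theorem~6.1.1]{dJ2}.) Apply this to $x',x'' \in X_H$. Then subdivide the chain, using the density of $C$-points on each curve. We obtain connected smooth affinoid curves $Z_1,\dots,Z_N$, morphisms $f_i: Z_i \to X_H$, and points $a_i \neq b_i$ of $Z_i(C)$ with the following properties.
\begin{itemize}
\item
The points $a_i$ and $b_i$ are joined by an arc in the interior of $Z_i$.
\item
We have $f_1(a_1) = x'$, $f_N(b_N) = x''$, and $f_i(b_i) = f_{i+1}(a_{i+1})$ for $i<N$.
\item
The map $f_i$ lands in an open subspace $U_i$ admitting an \'etale map $\xi_i: U_i \to \mathbb{A}^d$.
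\end{itemize}
Read indices modulo $N$, and identify each $b_i$ with $a_{i+1}$. The result is a nodal affinoid curve $V_0$ with a morphism $f: V_0 \to X$.

\emph{Step 2: coordinates.}
The map $Z_i \times U_i \to Z_i \times \mathbb{A}^d$ given by $(z,u) \mapsto (z, \xi_i(u) - \xi_i(f_i(z)))$ is \'etale, and it identifies the graph of $f_i$ with the zero section. Local inverses along the zero section exist and are unique. Since $Z_i$ is compact, we get a small closed polydisc $\Delta \subset \mathbb{A}^d$ around $0$ and morphisms $e_i: Z_i \times \Delta \to U_i$ with
\[
e_i(z,0) = f_i(z), \qquad \xi_i(e_i(z,w)) = \xi_i(f_i(z)) + w.
\]
Around the image in $X$ of the $i$-th node, choose a neighborhood $W_i$ and an isomorphism $\eta_i$ from $W_i$ to the closed unit polydisc, sending that point to $0$. Take $W_i$ so small that $X_H \to X$ has sections over $W_i$ through $f_i(b_i)$ and through $f_{i+1}(a_{i+1})$. For $i<N$ these two sheets coincide, and for $i=N$ they pass through $x''$ and $x'$. We also regard $\eta_i$ as a coordinate on these sheets.

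Choose disjoint closed discs $\{|s_i| \leq 1\}$ centered at $b_i$ and $\{|t_i| \leq 1\}$ centered at $a_{i+1}$, lying in the interiors of $Z_i$ and $Z_{i+1}$. After shrinking them and $\Delta$, we may assume that $e_i$ and $e_{i+1}$ map their products with $\Delta$ into the corresponding sheets. Let $Z_i^*$ be the affinoid obtained from $Z_i$ by removing the open discs $|s_i|<1$ and $|t_{i-1}|<1$. For $\tau \in C$ with $|\tau|<1$, let $V_\tau$ be obtained by glueing the $Z_i^*$ to the spaces
\[
N_{i,\tau} = \{|s_i| \leq 1, \ |t_i| \leq 1, \ s_i t_i = \tau\}
\]
along the circles $|s_i|=1$ and $|t_i|=1$. For $\tau = 0$ this recovers $V_0$. For $\tau \neq 0$, the curve $V_\tau$ is smooth, connected, separated, and quasicompact, and it has nonempty boundary. An irreducible separated quasicompact curve is affinoid or projective \cite{FM}, so $V_\tau$ is affinoid.

\emph{Step 3: deforming the map.}
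We seek a morphism $V_\tau \to X$ which is given on $Z_i^*$ by $z \mapsto e_i(z,w_i(z))$, and on $N_{i,\tau}$ by $A_i(s_i) + B_i(t_i)$ in the coordinate $\eta_i$. The unknowns are
\[
w_i \in \calO(Z_i^*)^d, \qquad A_i \in C\langle s_i \rangle^d, \qquad B_i \in (t_i C\langle t_i \rangle)^d.
\]
These maps glue if and only if
\begin{align*}
\eta_i(e_i(z,w_i(z))) - A_i(s_i) - B_i(\tau/s_i) &= 0 \qquad \text{on } |s_i|=1, \\
\eta_i(e_{i+1}(z,w_{i+1}(z))) - A_i(\tau/t_i) - B_i(t_i) &= 0 \qquad \text{on } |t_i|=1.
\end{align*}
Write this system as $\Phi_\tau(\zeta) = 0$, where $\zeta = (w_i,A_i,B_i)_i$. The Banach spaces containing $\zeta$ and $\Phi_\tau(\zeta)$ do not depend on $\tau$. The map $f$ gives a solution $\zeta_0$ for $\tau=0$, namely $w_i=0$, $A_i = \eta_i \circ f_i$, $B_i = \eta_i \circ f_{i+1}$.

The derivative $\delta$ of $\Phi_0$ at $\zeta_0$ is the \v{C}ech differential of the vector bundle $f^* T_X$, for the covering of $V_0$ by $\coprod_i Z_i^*$ and $\coprod_i N_{i,0}$. As $V_0$ is affinoid, $\delta$ is surjective by Tate's theorem. By the open mapping theorem, there is $c \geq 1$ such that each element $h$ of the target has a preimage of norm at most $c\|h\|$. Write
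\[
\Phi_\tau(\zeta_0 + \zeta) = \Phi_\tau(\zeta_0) + \delta(\zeta) + Q_\tau(\zeta).
\]
The difference $\Phi_\tau - \Phi_0$ is a linear map of norm at most $|\tau|$, and the nonlinear terms of $\Phi_0$ are fixed convergent power series in the $w_i$. So for $\rho$ and $|\tau|$ small, $Q_\tau$ has Lipschitz constant at most $1/(2c)$ on the ball of radius $\rho$. Fix such a $\rho \leq 1$, and choose $\tau \neq 0$ so small that in addition $\|\Phi_\tau(\zeta_0)\| \leq \rho/c$. Starting from $\zeta_0$, repeatedly subtract a preimage under $\delta$ of the current error, chosen with the bound above. This stays within distance $\rho$ of $\zeta_0$ and at least halves the error at each step. It therefore converges to a solution. Put $V = V_\tau$, with the resulting morphism to $X$.

\emph{Step 4: the monodromy.}
The parts of the arcs from Step~1 which lie in the $Z_i^*$, together with the skeleta of the annuli $N_{i,\tau}$, form a loop in the interior of $V$. Let $Y$ be the component of the interior containing it. Choose a $C$-point $z$ of $N_{N,\tau}$ with $|s_N|, |t_N| < 1$. Then $z \in Y$, and the image of $z$ lies in $W_N$. Use an \'etale path in $W_N$ to identify $\LL_z$ with $\LL_x$. Under this identification, the sheets over $W_N$ through $x'$ and $x''$ give the cosets $H$ and $gH$.

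By construction, the map $V \to X$ lifts to $X_H$ on each $Z_i^*$ and on each $N_{i,\tau}$ with $i<N$, and these lifts agree on overlaps. On $N_{N,\tau}$, the lift from $Z_1^*$ continues into the sheet through $x'$, and the lift from $Z_N^*$ continues into the sheet through $x''$. Following the loop, we see that $(z,H)$ and $(z,gH)$ lie in the same component of $Y \times_X X_H$. By Definition~\ref{D:monodromy}(a), some element of the monodromy group of $\LL|_Y$ carries $H$ to $gH$. That element lies in $gH$.
\end{proof}

\subsection{The correspondence}

\begin{theorem} \label{T:main}
Let $X$ be a connected smooth rigid space over $C$ without boundary. For a vector bundle $\calE$ of degree $0$ on $\FF_X$, the following conditions are equivalent.
\begin{enumerate}
\item[(a)]
We have $\calE \cong \calE(\LL)$, where $\LL$ is a successive extension of local systems admitting lattices.
\item[(b)]
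We have $H^1(\FF_S, \calE^{\otimes n}(1)) = 0$ for every $n \geq 1$ and every affinoid perfectoid $S$ over $X$.
\item[(c)]
The bundle $\calE$ is nef.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume (a). By Lemma~\ref{L:extension}, the pullback of $\LL$ to any affinoid perfectoid $S$ has a lattice, and hence so do its tensor powers. Proposition~\ref{P:KL}(d) gives (b). By Lemma~\ref{L:H1 to nef}, (b) implies (c).

Assume (c). By Proposition~\ref{P:KL}(c), any slope $\mu$ of $\calE$ at any point satisfies $n\mu + 1 > 0$ for all $n$, so $\mu \geq 0$. Since $\calE$ has degree $0$, it is pointwise semistable. Thus $\calE \cong \calE(\LL)$ for a local system $\LL$, by Definition~\ref{D:global}. By Lemma~\ref{L:distal}, it remains to show that $\LL$ is distal.

Suppose that some element $g$ of the monodromy group has an eigenvalue of nonzero valuation. This is an open condition on $g$, so there is a compact open subgroup $H$ such that it holds throughout $gH$. Note that $g \notin H$, since $H$ is compact. Take $Y \subset V \to X$ as in Proposition~\ref{P:smoothing}. Then $\LL|_Y$ is not distal. On the other hand, $V$ has an affinoid perfectoid pro-finite \'etale cover $S$ \cite[Lemma~9.2.5]{KL}, and $\calE$ is nef on $\FF_S$. This contradicts Proposition~\ref{P:curve}.
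\end{proof}

\begin{theorem} \label{T:proper}
Let $X$ be a connected smooth proper rigid space over a complete nonarchimedean extension $K$ of $\Qp$. Then the functor $\LL \mapsto \calE(\LL)$ induces tensor equivalences among the following categories.
\begin{enumerate}
\item[(a)]
The category of continuous representations of the profinite group $\pi_1^{\text{\'et}}(X)$ on finite-dimensional $\Qp$-vector spaces.
\item[(b)]
The category of vector bundles $\calE$ of degree $0$ on $\FF_X$ such that $H^1(\FF_S, \calE^{\otimes n}(1)) = 0$ for every $n \geq 1$ and every affinoid perfectoid $S$ over $X$.
\item[(c)]
The category of numerically flat vector bundles on $\FF_X$.
\end{enumerate}
\end{theorem}
\begin{proof}
The category (a) is the full subcategory of local systems admitting a lattice. By Definition~\ref{D:global}, Proposition~\ref{P:KL}(d), and Lemma~\ref{L:H1 to nef}, it embeds fully faithfully into (b), which is contained in (c).

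Let $\calE$ be numerically flat. As in the proof of Theorem~\ref{T:main}, we have $\calE \cong \calE(\LL)$ for a local system $\LL$ on $X$. Let $C$ be a completed algebraic closure of $K$. By Theorem~\ref{T:main} and Lemma~\ref{L:extension}, applied on each component of $X_C$, the pullback of $\LL$ to $X_C$ has a lattice $\Lambda$.

Cover $X$ by finitely many affinoids $U_i$ on which $\LL$ has lattices $\Lambda_i$. For large $b$, we have $p^b \Lambda_i \subseteq \Lambda \subseteq p^{-b}\Lambda_i$ on each $U_{i,C}$. Thus $\Lambda$ is given there by a closed and open subspace of the finite \'etale $U_{i,C}$-space $p^{-b}\Lambda_i/p^b \Lambda_i$. These subspaces are defined over a finite Galois extension $K'$ of $K$. So $\Lambda$ is defined over $K'$, and the sum of its Galois conjugates is a lattice in $\LL$ over $X$.
\end{proof}

\section{An ample cone}

To conclude, we work out an example in which the constant in the Harnack inequality can be made sharp.

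\setcounter{theorem}{0}
\begin{hypothesis}
Throughout this section, let $F$ be the tilt of $\mathbb{C}_p$. Choose $q \in F^\times$ with $L = v(q) > 0$, and a rational number $D \geq 0$. Let $V$ be the affinoid obtained from the Tate curve $\mathbb{G}_m/q^{\ZZ}$ by removing the open disc $v(z-1) > D$. Let $R$ be the completed perfection of $\calO(V)$, and let $S$ be the associated affinoid perfectoid space. Put
\[
c = 2 + L/D,
\]
with $c = +\infty$ if $D=0$.
\end{hypothesis}

\subsection{An obstruction to sections}

\begin{defn}
Let $\tilde{V} \subset \mathbb{G}_m$ be the preimage of $V$. It is the complement of the discs $v(z-q^j) > jL + D$ for $j \in \ZZ$, and its group of deck transformations is generated by $\sigma(z) = qz$. Write $\tilde{S}$ for the perfection of $\tilde{V}$. For $a,m \in \ZZ$, let $\calL_{a,m}$ be the line bundle on $\FF_S$ whose local sections are the local sections $f$ of $\calO(m)$ over $\tilde{S}$ satisfying
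\[
\sigma^* f = p^a f.
\]
Thus $\calL_{a,m} = \calE(\LL)^{\otimes a}(m)$ for a local system $\LL$ of rank $1$. Locally on $S$, this bundle is isomorphic to $\calO(m)$.
\end{defn}

\begin{prop} \label{P:vanishing}
If $m>0$ and $p^{a/m} + p^{-a/m} > c$, then $H^0(\FF_S, \calL_{a,m}) = 0$.
\end{prop}
\begin{proof}
The hypothesis forces $D>0$. Let $x_j \in \tilde{V}$ be the Gauss point of the circle $v(z) = jL$, and let $y_j$ be the Gauss point of the disc $v(z - q^j) \geq jL + D$. Let $U$ be the affinoid part of $\tilde{V}$ where $-L \leq v(z) \leq L$, and let $R_U$ be the completed perfection of $\calO(U)$. In the evident skeleton of $U$, the interior vertex $x_0$ is joined to $x_1$ and $x_{-1}$ by edges of length $L$, and to $y_0$ by an edge of length $D$. By Lemma~\ref{L:superharmonic},
\begin{equation} \label{eq:three points}
v(h(x_1)) + v(h(x_{-1})) \leq c \, v(h(x_0)) \qquad (h \in R_U^\circ).
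\end{equation}

Suppose that $f$ is a nonzero section of $\calL_{a,m}$. We first check that $f$ is nonzero at $x_0$. Otherwise, by Lemmas~\ref{L:three circles} and~\ref{L:doubling}, it would vanish at all points of type $2$ on the open edge from $x_0$ to $y_0$. By continuity it would vanish at $y_0$, and by equivariance at all of the $x_j$ and $y_j$. These points include the Shilov boundary of $U$, so $f$ would vanish on $U$. The translates of $U$ cover $\tilde{V}$, so this is a contradiction.

Viewing $x_j$ as a multiplicative seminorm, put
\[
w_j(r) = -r \log_p \lambda(x_j^{1/r})(f) \qquad (r>0).
\]
These are finite continuous functions of $r$. For an element $\sum_i p^i [h_i]$ of $W(R_U^\circ)[p^{-1}]$ in place of $f$, the same formula gives $\min_i \{v(h_i(x_j)) + ri\}$. Apply \eqref{eq:three points} to each $h_i$ and pass to the limit. We obtain
\begin{equation} \label{eq:concavity}
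w_1(r_+) + w_{-1}(r_-) \leq c\, w_0(r) \qquad \text{whenever } r_+ + r_- = cr.
\end{equation}
The equations $\sigma^* f = p^a f$ and $\varphi(f) = p^m f$ give
\[
w_{\pm 1}(r) = w_0(r) \pm ar, \qquad w_0(pr) = p\, w_0(r) - mpr.
\]
So the function $G(r) = w_0(r)/r + m \log_p r$ satisfies $G(pr) = G(r)$. It therefore attains a minimum at some $r$. Put $b = p^{a/m} + p^{-a/m}$ and $r_\pm = c r p^{\pm a/m}/b$. Then $r_+ + r_- = cr$, and
\begin{align*}
w_{\pm 1}(r_\pm) &= r_\pm \big(G(r_\pm) - m \log_p r_\pm \pm a\big) \\
&\geq r_\pm \big(G(r) - m \log_p r + m \log_p (b/c)\big).
\end{align*}
Adding the two inequalities gives
\[
w_1(r_+) + w_{-1}(r_-) \geq c\, w_0(r) + crm \log_p(b/c).
\]
Since $b>c$, this contradicts \eqref{eq:concavity}.
\end{proof}

\subsection{Construction of sections}

In the opposite range, we construct sections as Poincar\'e series.

\begin{lemma} \label{L:decay}
Let $\mu>1$ satisfy $\mu + \mu^{-1} < c$. Then there exist $\epsilon>0$ and a unit $g \in \calO(\tilde{V})$ such that for each $i \in \ZZ$, on the region $iL \leq v(z) < (i+1)L$ we have
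\[
v(g) \geq \epsilon \max\{1, \mu^i\}.
\]
\end{lemma}
\begin{proof}
Put $n_j = \lceil \mu^j \rceil$. The product
\[
g_0 = \prod_{j=0}^\infty (1 - q^j/z)^{-n_j}
\]
converges on $\tilde{V}$ to a unit. On the $i$-th region, the function $(1-q^j/z)^{-1}$ has valuation at least $(i-j)L$ if $j<i$, at least $-D$ if $j=i$, and $0$ if $j>i$. Thus $v(g_0) = 0$ when $i<0$, while for $i \geq 0$,
\[
v(g_0) \geq L \sum_{j=0}^{i-1} (i-j) n_j - D n_i
= \mu^i \left( \frac{L\mu}{(\mu-1)^2} - D + o(1) \right) \qquad (i \to \infty).
\]
The condition $\mu + \mu^{-1} < c$ says exactly that $L\mu/(\mu-1)^2 > D$. We may thus take $g$ to be $g_0$ times a nonzero constant of large valuation.
\end{proof}

\begin{prop} \label{P:generation}
If $m>0$ and $p^{a/m} + p^{-a/m} < c$, then $\calL_{a,m}$ is generated by global sections.
\end{prop}
\begin{proof}
We use the following facts from \cite{FF} and \cite[\S II.2]{FS}. For $h$ topologically nilpotent, $\log[1+h]$ is a section of $\calO(1)$. Over an algebraically closed field, $1+h \mapsto \log[1+h]$ is a $\Qp$-linear isomorphism, and two $\Qp$-linearly independent sections of $\calO(1)$ have no common zero. In particular, if $h,h'$ are nonzero and $v(h)/v(h') \notin p^{\ZZ}$, then $\log[1+h]$ and $\log[1+h']$ have no common zero.

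The case $a=0$ follows by taking $h,h' \in F$. Using the automorphism $z \mapsto z^{-1}$, we may therefore assume that $a>0$. Choose $\mu > p^{a/m}$ with $\mu + \mu^{-1} < c$, and take $g$ as in Lemma~\ref{L:decay}. For $\kappa \in F^\times$ with $v(\kappa) \geq 0$, put
\[
h_\kappa = \sum_{j \in \ZZ} \big(\kappa \cdot g \circ \sigma^{mj}\big)^{p^{-aj}}.
\]
On the $i$-th region, the $j$-th term has valuation at least $\epsilon p^{-aj} \max\{1, \mu^{i+mj}\}$. This bound is positive and tends to $+\infty$ as $j \to \pm\infty$. So the series converges on each affinoid in $\tilde{S}$ to a topologically nilpotent function. Moreover $h_\kappa \circ \sigma^m = h_\kappa^{p^a}$, so $\sigma^m$ multiplies $\log[1+h_\kappa]$ by $p^a$. Consequently
\[
f_\kappa = \prod_{i=0}^{m-1} \log[1 + h_\kappa \circ \sigma^i]
\]
satisfies $\sigma^* f_\kappa = p^a f_\kappa$, and is a section of $\calL_{a,m}$.

Fix $x \in \tilde{V}$. The valuations at $x$ of the terms of $h_\kappa$ are affine functions of $v(\kappa)$, with distinct positive slopes $p^{-aj}$. On any bounded interval, only finitely many of them contribute to the minimum. So for $v(\kappa)$ outside a locally finite set, $h_\kappa(x)$ is nonzero and its valuation is given by this minimum, which is a continuous strictly increasing positive function of $v(\kappa)$. Since $v(F^\times)$ is dense, we can choose first $\kappa$ and then $\kappa'$ so that for all $0 \leq i,i' < m$, the elements $h_\kappa(\sigma^i x)$ and $h_{\kappa'}(\sigma^{i'}x)$ are nonzero and the ratio of their valuations is not in $p^{\ZZ}$. Then $f_\kappa$ and $f_{\kappa'}$ have no common zero on the fibre of the relative curve over $x$.

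The sections $f_\kappa$ thus generate $\calL_{a,m}$ on every fibre. By \cite[Lemmas~2.3.12, 5.3.4, and~6.3.3]{KL}, they generate it on the scheme $\FF_S$.
\end{proof}

\subsection{The cone and its consequences}

\begin{theorem} \label{T:cone}
For $a \in \ZZ$ and $m>0$, the line bundle $\calL_{a,m}$ is globally ample if and only if
\[
p^{a/m} + p^{-a/m} < c.
\]
If $p^{a/m} + p^{-a/m} > c$, then no positive power of $\calL_{a,m}$ has a nonzero section.
\end{theorem}
\begin{proof}
Suppose that $p^{a/m} + p^{-a/m} < c$. For large $t$, the same inequality holds for the pair $(ta, tm-1)$. By Proposition~\ref{P:generation}, $\calL_{a,m}^{\otimes t} = \calL_{ta,tm-1} \otimes \calO(1)$ is the tensor product of a globally generated bundle and a globally ample one. So it is globally ample, as is $\calL_{a,m}$ by Proposition~\ref{P:KL}(a).

Suppose instead that $p^{a/m} + p^{-a/m} \geq c$. Then $a \neq 0$, because $c>2$. For every $t \geq 2$, Proposition~\ref{P:vanishing} applies to the pair $(ta,tm-1)$. Hence $\calL_{a,m}^{\otimes t}(-1)$ has no nonzero section, and $\calL_{a,m}$ is not globally ample. The last assertion follows from Proposition~\ref{P:vanishing} applied to $(ta,tm)$.
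\end{proof}

\begin{cor} \label{C:no sections}
Suppose that $D$ is so large that $c < p^{1/2} + p^{-1/2}$. Then the line bundle $\calL = \calL_{1,1}$, which is locally on $S$ isomorphic to $\calO(1)$, has the following properties.
\begin{enumerate}
\item[(a)]
We have $H^0(\FF_S, \calL^{\otimes t}) = 0$ for all $t \geq 1$.
\item[(b)]
The $\Qp$-vector space $H^1(\FF_S, \calL)$ contains an invertible module over an untilt of $R$. In particular, it is infinite-dimensional.
\end{enumerate}
\end{cor}
\begin{proof}
Part (a) follows from Theorem~\ref{T:cone}. For (b), a nonzero element of $P_{F,1}$ cuts out a Cartier divisor $\Spec(R^\sharp)$ in $\FF_S$, where $R^\sharp$ is an untilt of $R$. This gives an exact sequence
\[
0 \to \calL \to \calL_{1,2} \to \calL_{1,2}|_{\Spec(R^\sharp)} \to 0.
\]
By Proposition~\ref{P:vanishing}, the middle term has no nonzero sections. So the sections of the last term inject into $H^1(\FF_S, \calL)$.
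\end{proof}

\begin{remark}
For $D>0$, let $\mu_0>1$ be the solution of $\mu_0 + \mu_0^{-1} = c$. The cone in Theorem~\ref{T:cone} is $|a| < m \log_p \mu_0$. Its slope is irrational unless $c = p^j + p^{-j}$ for some integer $j$. Indeed, $\mu_0$ is either rational or conjugate to $\mu_0^{-1}$, whereas all conjugates of a rational power of $p$ have the same complex absolute value.
\end{remark}

\begin{remark} \label{R:boundary}
When $D=0$, the loop in $V$ passes through the Shilov boundary. Theorem~\ref{T:cone} then says that $\calL_{a,m}$ is globally ample for all $a$ and all $m>0$. So $\calL_{1,0}$ is nef, although its local system is not distal. Thus, at least in characteristic $p$, monodromy along a loop through the boundary need not obstruct positivity.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BPR}
M. Baker, S. Payne, and J. Rabinoff, On the structure of non-archimedean analytic curves, in \emph{Tropical and Non-Archimedean Geometry}, Contemp. Math. 605, Amer. Math. Soc., 2013.

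\bibitem{Ber}
V.G. Berkovich, \emph{Integration of One-forms on $p$-adic Analytic Spaces}, Annals of Math. Studies 162, Princeton Univ. Press, 2007.

\bibitem{CL}
G. Coeur\'e and J.-J. Loeb, A counterexample to the Serre problem with a bounded domain of $\mathbb{C}^2$ as fiber, \emph{Ann. of Math.} 122 (1985).

\bibitem{dJ}
A.J. de Jong, \'Etale fundamental groups of non-Archimedean analytic spaces, \emph{Compositio Math.} 97 (1995).

\bibitem{dJ2}
A.J. de Jong, Crystalline Dieudonn\'e module theory via formal and rigid geometry, \emph{Publ. Math. IH\'ES} 82 (1995).

\bibitem{DPS}
J.-P. Demailly, T. Peternell, and M. Schneider, Compact complex manifolds with numerically effective tangent bundles, \emph{J. Algebraic Geom.} 3 (1994).

\bibitem{DMY}
H. Diao, Y.S. Moon, and Z. Yao, A $p$-adic monodromy theorem for curves, arXiv:2609.11106.

\bibitem{Du}
H. Du, $p$-adic Hodge theory of de Rham local systems, II: semistable reduction theorem and monodromy, arXiv:2612.02411.

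\bibitem{FF}
L. Fargues and J.-M. Fontaine, Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique, \emph{Ast\'erisque} 406 (2018).

\bibitem{FS}
L. Fargues and P. Scholze, Geometrization of the local Langlands correspondence, arXiv:2102.13459.

\bibitem{FM}
J. Fresnel and M. Matignon, Sur les espaces analytiques quasi-compacts de dimension 1 sur un corps valu\'e complet ultram\'etrique, \emph{Ann. Mat. Pura Appl.} 145 (1986).

\bibitem{KL}
K.S. Kedlaya and R. Liu, Relative $p$-adic Hodge theory: Foundations, \emph{Ast\'erisque} 371 (2015); arXiv:1301.0792.

\bibitem{NS}
M.S. Narasimhan and C.S. Seshadri, Stable and unitary vector bundles on a compact Riemann surface, \emph{Ann. of Math.} 82 (1965).

\bibitem{Sk}
H. Skoda, Fibr\'es holomorphes \`a base et \`a fibre de Stein, \emph{Invent. Math.} 43 (1977).

\bibitem{Th}
A. Thuillier, \emph{Th\'eorie du potentiel sur les courbes en g\'eom\'etrie analytique non archim\'edienne. Applications \`a la th\'eorie d'Arakelov}, thesis, Universit\'e de Rennes~1, 2005.

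\bibitem{Za}
D. Zaffran, Holomorphic functions on bundles over annuli, \emph{Math. Ann.} 341 (2008).

\end{thebibliography}

\end{document}
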